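\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\def\BB{{\mathbb B}}
\def\CC{{\mathbb C}}
\def\FF{{\mathbb F}}
\def\PP{{\mathbb P}}
\def\ZZ{{\mathbb Z}}
\def\EE{{\mathbf E}}
\def\Hcal{{\mathcal H}}
\def\Mcal{{\mathcal M}}
\def\Mt{\widetilde{\mathcal M}}
\def\hh{{\mathfrak h}}
\def\G{\Gamma}
\def\bs{\backslash}
\def\Ar{\mathit{Art}}
\def\arbar{\overline{\mathit{Art}}}
\def\Br{\mathit{Br}}
\newcommand\aut{\operatorname{Aut}}
\newcommand\GL{\operatorname{GL}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\pic{\operatorname{Pic}}
\newcommand\grad{\operatorname{grad}}
\newcommand\Hess{\operatorname{Hess}}
\newcommand\re{\operatorname{Re}}
\newcommand\im{\operatorname{Im}}
\newcommand\CAT{\operatorname{CAT}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

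\begin{document}

\title[The homotopy type of Del Pezzo moduli]{Artin groups and the homotopy type of the moduli spaces of Del Pezzo surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Looijenga presented the orbifold fundamental groups of the moduli spaces of Del Pezzo surfaces of degree 5, 4 and 3 as quotients of affine Artin groups. We show that one more relation, which has the same form in every degree and is redundant in his cases, extends this presentation to degrees 2 and 1. In degree one the group is the Artin group of type $\hat E_8$ modulo two relations. We also prove that the moduli orbifold in degree one is aspherical. The presentation therefore determines the homotopy type in every degree at most five.
\end{abstract}

\maketitle

\section*{Introduction}

Let $1\le d\le 5$ and put $r=9-d$. The ordered $r$-tuples of points in general position in $\PP^2$, taken up to projective equivalence, form a smooth affine variety $\Mt(d)$ of dimension $10-2d$. It parameterizes the marked Del Pezzo surfaces of degree $d$. A Weyl group $W$ acts on it by changing the marking, and the quotient orbifold $\Mcal(d)$ is the moduli stack of these surfaces. We write $G_d$ for its orbifold fundamental group. This is the equivariant fundamental group $\pi_1^W(\Mt(d))$, an extension of $W$ by $\pi_1(\Mt(d))$. For $d=2,1$ the element $-1\in W$ acts trivially and defines a central element of order two in $G_d$, the Geiser resp.\ Bertini involution. Dividing by it gives the \emph{reduced} group $\bar G_d$. For $d\ge3$ we put $\bar G_d=G_d$.

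The following is known about these groups. Libgober \cite{lib} showed that $G_3$ is a quotient of the Artin group of type $E_6$. Looijenga \cite{loo} identified $G_5$, $G_4$ and $G_3$ with what he calls the reduced Artin groups of type $\hat A_4$, $\hat D_5$ and $\hat E_6$. Allcock, Basak and Looijenga \cite{abl} recently found another presentation of $G_3$, based on the Petersen graph. In degrees 2 and 1 the reduced Artin groups belong to other moduli problems: type $\hat E_7$ to pointed plane quartics, and type $\hat E_8$ to surfaces with a chosen singular anticanonical curve. Finite presentations covering these two degrees are due to L\"onne \cite{lon1,lon2}. They are built on the Dynkin graphs of Brieskorn--Pham singularities and have several families of relations besides the Artin relations.

As for the higher homotopy groups, $\Mt(5)$ is a point and $\Mt(4)\cong\Mcal_{0,5}$ is aspherical. Asphericity was proved for $d=3$ by Allcock \cite{al00} and for $d=2$ by Harris \cite{har}. Both proofs use a nonpositively curved space from which one removes totally geodesic divisors that are orthogonal or disjoint. We know of no earlier result for $d=1$.

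In this paper we extend Looijenga's presentation to all degrees $d\le5$ and prove that $\Mcal(1)$ is aspherical. For the presentation we let the anticanonical curve of \cite{loo} become smooth, which brings in the elliptic Artin groups of Van der Lek \cite{lek}. For asphericity we use the ball quotient of Heckman and Looijenga \cite{hl}. Its boundary hyperplanes are far from orthogonal, and their local complements need not even be aspherical. But only three of their four orbits have to be removed, and we find that these three form a reflection arrangement near every point.

\smallskip
\emph{Plan of the paper.} The results are stated in Section \ref{sect:results}, and the presentation is proved in Section \ref{sect:pres}. Section \ref{sect:cones} is auxiliary and supplies a curvature bound for the local arrangements that occur. Section \ref{sect:one} deals with asphericity in degree one. The last two sections do not depend on Section \ref{sect:pres}.

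\smallskip
\emph{Conventions.} We work over $\CC$. A superscript $\circ$ means that the arrangement under discussion has been removed. The \emph{ramification} of a space with an arrangement is the metric completion of the universal cover of the complement. For $\CAT(\kappa)$ spaces we follow \cite{bh}.

\section{Statement of the results}\label{sect:results}

\subsection*{A relation in the affine Artin group}
Let $R$ be the root system of type $A_4,D_5,E_6,E_7,E_8$ for $d=5,4,3,2,1$ respectively. We denote its simple roots by $\alpha_1,\dots,\alpha_r$ and its highest root by $\theta$, and put $\alpha_0=-\theta$. Let $\G$ be the affine diagram, with vertices $0,\dots,r$. Its Artin group $\Ar_\G$ has generators $t_0,\dots,t_r$, which braid if their vertices are joined and commute otherwise. Every proper full subdiagram has a Garside element. We write $\Delta$ for that of $\G-\{0\}$, and $\Delta_\perp$ for that of the diagram $\G_\perp$ obtained by deleting $0$ and its neighbors. In the five cases $\G_\perp$ has type $A_2$, $A_1+A_3$, $A_5$, $D_6$, $E_7$.

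We recall a definition from \cite{loo}. A vertex is \emph{special} if it is in the $\aut(\G)$-orbit of $0$. For distinct special vertices $i,j$, let $\Delta_i$ and $\Delta_{ij}$ be the Garside elements of $\G-\{i\}$ and $\G-\{i,j\}$. Conjugation by them defines automorphisms of these subdiagrams. They extend to automorphisms $g_i$ and $g_{ij}$ of $\G$, the first fixing $i$ and the second exchanging $i$ and $j$. Let $S(\G)$ be the group generated by all of these. The \emph{reduced Artin group} $\arbar_\G$ is $\Ar_\G\rtimes S(\G)$ modulo the relations $\Delta_ig_i\equiv1$ and $\Delta_{ij}g_{ij}\equiv1$.

The relation that we add is
\begin{equation}\label{eq:R}
t_0^3\,\Delta\equiv\Delta_\perp .
\end{equation}

\subsection*{The orbifold fundamental groups}

\begin{theorem}\label{thm:pres}
For every $d\le5$ the group $\bar G_d$ is the quotient of $\arbar_\G$ by the single relation \eqref{eq:R}. For $d\ge3$ this relation already holds in $\arbar_\G$. In the other two degrees:
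\begin{enumerate}
\item[(i)] $G_2\cong\ZZ/2\times\bar G_2$. If $0$ and $7$ are the special vertices of $\hat E_7$, then $\bar G_2$ is the quotient of $\Ar_{\hat E_7}$ by
\[
\Delta_{E_7}\equiv1,\qquad \Delta_{E_6}^2\equiv1,\qquad t_0\Delta_{E_6}\equiv\Delta_{E_6}t_7,\qquad \Delta_{D_6}\equiv t_0^3 .
\]
\item[(ii)] $G_1$ is the quotient of $\Ar_{\hat E_8}$ by
\[
\Delta_{E_8}^2\equiv1,\qquad t_0^3\Delta_{E_8}\equiv\Delta_{E_7},
\]
and $\Delta_{E_8}$ is the Bertini involution.
\end{enumerate}
The monodromy on the Picard lattice takes $t_i$ to the reflection in $\alpha_i$ (modulo $-1\in W$ in the case of $\bar G_2$ and $\bar G_1$).
\end{theorem}

The isomorphism $G_d\cong\arbar_\G$ for $d\ge3$ is \cite[Thm.~1.3]{loo}, and we use it as it stands. For $d\le2$ the relation \eqref{eq:R} cannot be dropped. In $\arbar_{\hat E_7}$ it kills a surface group of genus three, and for $\arbar_{\hat E_8}$ it changes the abelianization from $\ZZ/120$ to $\ZZ/60$.

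\subsection*{The homotopy type}

\begin{theorem}\label{thm:asph}
The moduli orbifold $\Mcal(1)$ has a contractible universal cover. Equivalently, the space of projective equivalence classes of eight ordered points in general position in $\PP^2$ is aspherical. Moreover, every finite subgroup of $G_1$ fixes a point of this cover, and so is conjugate to a group of automorphisms of a Del Pezzo surface of degree one.
\end{theorem}

Together with \cite{al00} and \cite{har} this gives a statement for all degrees.

\begin{corollary}\label{cor:all}
For every $d\le5$ the orbifold $\Mcal(d)$ is a $K(G_d,1)$, with $G_d$ as in Theorem \ref{thm:pres}. The kernel of $G_d\to W$ has a finite classifying space and cohomological dimension $10-2d$.
\end{corollary}

The range $d\le5$ is optimal. A Del Pezzo surface $S$ of higher degree is rigid and $\aut(S)^0$ is not simply connected, so its moduli stack $B\aut(S)$ has nonzero $\pi_2$.

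\section{Del Pezzo surfaces with an anticanonical curve}\label{sect:pres}

Let $Q\subset P$ be the root and weight lattices, with roots of square $2$, and put $\hh=\CC\otimes Q$. For $w\in W$ let $t(w)$ be its positive lift to the Artin group. It is represented by any path in $\hh^\circ$ from a point of the real fundamental chamber to its $w$-image along which all positive roots have imaginary part $\ge0$ \cite[\S2]{loo}.

A positive root $\alpha\ne\theta$ has $(\alpha,\theta)\in\{0,1\}$, and the value $0$ occurs for the roots of $\G_\perp$. The reflection $s_\theta$ makes exactly the other positive roots negative. Hence $t(s_\theta)=\Delta\Delta_\perp^{-1}$, and \eqref{eq:R} says that $t(s_\theta)\equiv t_0^{-3}$.

\subsection*{A family of root arrangements}
For $b=(b_2,b_3)\in\CC^2$ let $J_b$ be the group of smooth points of the projective cubic $y^2=4x^3-b_2x-b_3$. Integration of $dx/y$ identifies it with $\CC/\Omega_b$. The discrete group $\Omega_b$ has rank $2$ off the discriminant curve $D\subset\CC^2$, rank $1$ on $D-\{0\}$ and rank $0$ at the origin. Put
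\[
Y_b=\Hom(Q,J_b)=\hh/(\Omega_b\otimes P),
\]
and let $Y_b^\circ$ be the set of homomorphisms with no root in their kernel. These are the fibers of a submersion $Y^\circ\to\CC^2$. The group $W\times\CC^\times$ acts on $Y^\circ$, where $\CC^\times$ scales both $\hh$ and $\Omega_b$.

\begin{lemma}\label{lem:pairs}
The quotient orbifold of $Y^\circ$ by $W\times\CC^\times$ is the moduli stack of pairs $(S,K)$, where $S$ is a Del Pezzo surface of degree $d$ and $K$ is an irreducible anticanonical curve on $S$.
\end{lemma}

\begin{proof}
This is classical. A generator of $H^0(K,\omega_K)$ identifies $\pic^0(K)$ with $J_b$ for a unique $b$. A marking of $S$ then gives a point of $Y_b^\circ$ by restriction of line bundles. To extend this point to a degree preserving homomorphism from the whole Picard lattice to $\pic(K)$ is to choose a smooth point of $K$, and the translations permute these choices simply transitively. By \cite[Prop.~5.2]{loo} every such homomorphism comes from a marked surface containing $K$, unique up to unique isomorphism. That construction works in families.
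\end{proof}

In particular there is a homomorphism $\pi_1^W(Y^\circ)\to G_d$.

Let $N\subset\CC^2$ be the open set where $\Omega_b$ has no nonzero element of modulus $\le3$. Real scalars $\ge1$ preserve $N$, and large ones move any compact set into $N$. So $N$ is contractible, $\pi_1(N-D)$ is the braid group $\Br_3$, and $\pi_1^W(Y^\circ)$ can be computed over $N$.

Choose a real vector $z_0\in\theta^\perp$ on which the positive roots of $\G_\perp$ are positive and all roots have modulus $<1$. Then $*=z_0+\theta$ lies in the fundamental chamber and defines a section of $Y^\circ$ over $N$, which provides our base points. Fix the point $o\in N$ with $\Omega_o=4\ZZ+4\sqrt{-1}\,\ZZ$, and put $\Pi=\pi_1^W(Y_o^\circ,*)$. Over $N-D$ the family is topologically locally trivial, so $\Br_3$ acts on $\Pi$.

\begin{lemma}\label{lem:coinv}
The group $\pi_1^W(Y^\circ)$ is the largest quotient of $\Pi$ on which $\Br_3$ acts trivially.
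\end{lemma}

\begin{proof}
Over $N-D$ the equivariant fundamental group is $\Pi\rtimes\Br_3$. The preimage of $D$ is an irreducible hypersurface, so putting it back kills the normal closure of one meridian. We can take this meridian in the section, where it is a standard generator of $\Br_3$ and so generates $\Br_3$ normally.
\end{proof}

If $\Omega_b=4\ZZ$, then $Y_b$ is the adjoint torus and $*$ lies in the fundamental alcove. The paths from $*$ that make a positive half turn around one of the walls of this alcove define a homomorphism $\Ar_\G\to\pi_1^W(Y_b^\circ)$. It is the one on which the presentations of \cite{loo} are based. The same paths define elements $t_0,\dots,t_r$ of $\Pi$. Letting the imaginary period tend to infinity shows that the two sets of elements agree in $\pi_1^W(Y^\circ)$. The paths for $t_1,\dots,t_r$ make sense in every fiber over $N$, so these elements of $\Pi$ are fixed by $\Br_3$.

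\subsection*{The line in the direction of the highest root}
For $b\in N$ let $J_b'$ be $J_b$ minus the disk $|u|<1$ and minus the points of order two. On $z_0+u\theta$ a root takes one of the values $\pm2u$, $(\alpha,z_0)\pm u$ or $(\alpha,z_0)\neq0$. So $u\mapsto z_0+u\theta$ maps $J'_b$ to $Y_b^\circ$, and it takes $-1$ to $s_\theta$.

The coordinate $x$ identifies $J_b'/\pm1$ with a closed disk minus the roots of $4x^3-b_2x-b_3$. Let $F$ be the fundamental group of $J_o'/\pm1$, based at $u=1$. It is free of rank three, and we have a $\Br_3$-equivariant homomorphism $F\to\Pi$. Let $\deg:F\to\ZZ$ take the value $1$ on the positive meridians of the three punctures.

\begin{proposition}\label{prop:rel}
The image of $\gamma\in F$ in $\pi_1^W(Y^\circ)$ is $t_0^{\deg\gamma}$. The relation \eqref{eq:R} holds in $\pi_1^W(Y^\circ)$, and hence in $G_d$.
\end{proposition}

\begin{proof}
The closed disks form a bundle over the contractible set $N$, with boundary trivialized by $u$. So $\Br_3$ acts on $F$ by the usual braiding of the three roots. In the largest quotient of $F$ with trivial action the three standard generators become equal, so this quotient is $\deg:F\to\ZZ$. The path that runs from $u=1$ along the real axis, makes a positive half turn around $u=2$ and continues to $u=3$ is a positive meridian. Its image is $t_0$. The first assertion now follows from Lemma \ref{lem:coinv}.

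The path $u=e^{\sqrt{-1}\varphi}$, $0\le\varphi\le\pi$, runs clockwise along the boundary of the disk, so it has degree $-3$. Along its image all positive roots have imaginary part $\ge0$, so it represents $t(s_\theta)$.
\end{proof}

With \cite[Thm.~1.3]{loo} this proves Theorem \ref{thm:pres} for $d\ge3$.

\subsection*{Degree one}
Now $P=Q$. For $\lambda\in Q$ let $X_\lambda\in\Pi$ be the class of the segment from $*$ to $*+4\sqrt{-1}\,\lambda$. We use two results of Van der Lek \cite{lek}, in the form given in \cite[\S1.3]{is}.

First, $\Pi$ is generated by $\Ar_\G$ and the lattice $\{X_\lambda\}\cong Q$, with defining relations
\begin{equation}\label{eq:lek}
t_iX_\lambda=X_\lambda t_i\ \text{ if }(\lambda,\alpha_i)=0,\qquad
t_iX_\lambda t_i=X_{\lambda+\alpha_i}\ \text{ if }(\lambda,\alpha_i)=-1,
\end{equation}
for $0\le i\le8$. (Van der Lek's space is homotopy equivalent to a $\CC^\times$-bundle over $Y_o^\circ/W$. We have killed the central class of its fiber.)

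Second, $t_1,\dots,t_8$ and the lattice, subject to their Artin relations and to \eqref{eq:lek} for $i\ne0$, present a copy of $\Ar_\G$ with affine generator $X_\theta t(s_\theta)^{-1}$. In other words, $\Ar_\G$ contains a lattice $\{\xi_\lambda\}$ that satisfies \eqref{eq:lek} for $i\neq0$ and has $\xi_\theta=t_0t(s_\theta)$.

The three meridians of $F$ correspond to the three affine generators with which Ion and Sahi \cite{is} describe the action of $\Br_3$ on $\Pi$. Their description suggested the relation \eqref{eq:R}.

\begin{proof}[Proof of Theorem \ref{thm:pres} for $d=1$]
Let $G'$ be $\Ar_\G$ modulo \eqref{eq:R}. By the results just quoted, $\Pi$ is generated by $t_0,\dots,t_8$ and $X_\theta$. The loop $X_\theta$ comes from the loop $u=1+4\sqrt{-1}\,\tau$, $0\le\tau\le1$, in $F$. This is a simple loop of degree $-2$ around the punctures $2$ and $2+2\sqrt{-1}$. Together with the two loops used in Proposition \ref{prop:rel} it generates $F$. In particular that proposition gives a surjection $G'\to\pi_1^W(Y^\circ)$. We construct a left inverse.

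We claim that $t_i\mapsto t_i$, $X_\lambda\mapsto\xi_\lambda$ defines a homomorphism $\phi:\Pi\to G'$. In $G'$ we have $\xi_\theta=t_0^{-2}$. So both relations \eqref{eq:lek} for $i=0$ say that $t_0$ commutes with $\xi_\lambda$. The $\lambda$ with this property form a subgroup $Q'\subset Q$ that contains $\theta$.

Let $8$ be the neighbor of $0$. Then $\xi_{\alpha_8-\theta}=t_8\xi_{-\theta}t_8=t_8t_0^2t_8$, which commutes with $t_0$ by the braid relation. So $\alpha_8\in Q'$. If $\alpha_i\in Q'$ and $j\notin\{0,8\}$ is a neighbor of $i$, then $\xi_{\alpha_i+\alpha_j}=t_j\xi_{\alpha_i}t_j$ commutes with $t_0$, so $\alpha_j\in Q'$. Hence $Q'=Q$, which proves the claim.

The composite $F\to\Pi\to G'$ is $\gamma\mapsto t_0^{\deg\gamma}$, because this is true on our three generators. So $\phi$ is $\Br_3$-invariant on the image of $F$ and on $t_1,\dots,t_8$, and hence on $\Pi$. By Lemma \ref{lem:coinv} it descends to the desired left inverse. Thus $\pi_1^W(Y^\circ)\cong G'$.

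In degree one every anticanonical curve is irreducible, so the stack of Lemma \ref{lem:pairs} is a $\PP^1$-bundle over $\Mcal(1)$. Therefore $G_1$ is $G'$ modulo the class of a circle orbit, which is $\Delta^2$. The Bertini involution corresponds to the element $(-1,-1)\in W\times\CC^\times$, which acts trivially on $Y^\circ$. It is represented by half a circle orbit, that is, by $\Delta$. Finally, $\arbar_{\hat E_8}$ is $\Ar_{\hat E_8}$ modulo $\Delta\equiv1$, so $\bar G_1$ is as asserted.
\end{proof}

\subsection*{Degree two}

\begin{proof}[Proof of Theorem \ref{thm:pres} for $d=2$]
The sign character of $W$ is $-1$ on the Geiser involution, so $G_2\cong\ZZ/2\times\bar G_2$.

By \cite[Thm.~1.4]{loo}, the first three relations in (i) present $\arbar_{\hat E_7}$, and this is the orbifold fundamental group of the universal plane quartic. It maps onto the mapping class group of a pointed genus three surface $(C,q)$. The kernel of $\arbar_{\hat E_7}\to\bar G_2$ is $\pi_1(C,q)$, which embeds in that mapping class group by point pushing. By Proposition \ref{prop:rel} the element $\beta=\Delta_{D_6}t_0^{-3}$ lies in this kernel. The nonseparating simple loops generate $\pi_1(C,q)$ and form one orbit of the mapping class group. So it suffices to show that $\beta$ pushes $q$ along such a loop.

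The Artin generators map to Dehn twists along a chain of curves $c_0,\dots,c_6$ and a curve $e$ meeting $c_3$, with $t_0\mapsto T_{c_0}$ \cite[Figure~1]{loo}. The curves $c_0,c_2,c_4,c_6$ cut $C$ into two four-holed spheres. One contains $q$. The other contains $e$, which separates $c_0,c_2$ from $c_4,c_6$ in it.

A regular neighborhood of the $D_6$-configuration $e,c_2,\dots,c_6$ has three boundary curves $a_1,a_2,a_3$, where $a_3$ is the one that bounds a pair of pants with $c_2$ and $e$. The element $\Delta_{D_6}$ acts as $T_{a_1}T_{a_2}T_{a_3}^2$ (\cite{mat}, \cite[Prop.~2.12]{lp}). In our configuration $a_3$ is isotopic to $c_0$, one of the others, say $a_1$, bounds a disk not containing $q$, and $a_2$ and $c_0$ bound an annulus containing $q$. So $\beta$ acts as $T_{a_2}T_{c_0}^{-1}$, which is the push along the core of this annulus.
\end{proof}

\section{Lauricella cones}\label{sect:cones}

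We shall need that the ramifications of the mirror arrangements of a few complex reflection groups are $\CAT(0)$. This is an instance of a conjecture of Panov and Petrunin \cite{pp}, which extends one of Allcock \cite{al13}. They prove it in rank two. We know of no reference for our two groups of higher rank, so we include a proof.

Let $m\ge2$ and $0<\mu<1/m$, and put $p=1-m\mu$. Let $V=V_m=\{z\in\CC^m:\sum z_i=0\}$, with the arrangement of the hyperplanes $z_i=z_j$. We regard functions on $V$ as translation invariant functions on $\CC^m$. The integrals of $\eta=\prod(t-z_i)^{-\mu}dt$ between the points $z_i$ are the \emph{periods}.

We use the following standard facts, which have analogues for unequal positive weights with sum $<1$ (\cite{dm}, \cite[\S1]{lau}). The periods span a space of dimension $m-1$, and any basis is a local coordinate system on $V^\circ$. They are homogeneous of degree $p$ and satisfy
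\begin{equation}\label{eq:epd}
(z_i-z_j)\partial_i\partial_jf=\mu(\partial_if-\partial_jf)\qquad(i\ne j).
\end{equation}
Their monodromy is irreducible and preserves a positive definite Hermitian form. This form defines a flat K\"ahler metric $g$ on $V^\circ$, unique up to scale. Let $X_m(\mu)$ be its ramification. For $m=1$ we let this be a point.

\begin{proposition}\label{prop:cat}
The space $X_m(\mu)$ is $\CAT(0)$.
\end{proposition}

The idea is to let $\mu$ increase to $1/m$. After a suitable isotopy, this shrinks the unit sphere of the cone monotonically to a point.

\subsection*{A potential}
Write $u\cdot z=\sum u_iz_i$ and $\varrho(u)=\prod|u_i|^{2\mu-2}$, and define
\[
\Phi(z)=\Phi_m(z)=\int_{u\in V,\ |u|=1}|u\cdot z|^{2p}\varrho(u).
\]
This function is continuous in $(z,\mu)$, positive for $z\ne0$, and satisfies $\Phi(cz)=|c|^{2p}\Phi(z)$.

For $z\in V^\circ$, any $m-1$ of the linear forms $u_1,\dots,u_m,u\cdot z$ are independent. Using them as local coordinates, we see that $\Phi$ is smooth in $(z,\mu)$ there. The second derivatives of $|w|^{2p}$ are locally integrable on $\CC$, so we may differentiate twice in $z$ under the integral sign.

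The integrand is homogeneous of degree $-2\dim_\CC V$, so we may also integrate over the affine space $\{u\in V:u\cdot z=1\}$. Let $\EE$ denote the mean on that space for the density $\varrho$. For $v\in V$ put $\xi=u\cdot v$, and let $\partial_v$ be the holomorphic derivative in the direction $v$. Then
\begin{equation}\label{eq:der}
\partial_v\Phi=p\Phi\,\EE\xi,\qquad
\partial_v\bar\partial_v\Phi=p^2\Phi\,\EE|\xi|^2,\qquad
\partial_v^2\Phi=-m\mu p\Phi\,\EE\xi^2 .
\end{equation}

\begin{lemma}\label{lem:pot}
For a suitable basis $(F_a)$ of the periods we have $\Phi=\sum|F_a|^2$. We may therefore take $g(v)=\partial_v\bar\partial_v\Phi$.
\end{lemma}

\begin{proof}
This is clear for $m=2$, so let $m\ge3$. Put
\[
H=p\,u_iu_j\,\varrho(u)\,|u\cdot z|^{2p}/(u\cdot z).
\]
Then $(\partial_{u_i}-\partial_{u_j})H$ is the integrand of $(z_i-z_j)\partial_i\partial_j\Phi-\mu(\partial_i\Phi-\partial_j\Phi)$. This is also the distributional derivative off the origin, because on almost every line in this direction $H$ has only singularities of order less than one. The function $H$ is homogeneous of degree $1-2\dim_\CC V$, so its flux through a sphere about the origin does not depend on the radius. By the divergence theorem its derivative has integral zero over the unit sphere. Thus $\Phi$ satisfies \eqref{eq:epd}.

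For a translation invariant function $f$ we have $\partial_v^2f=-\sum_{i<j}(v_i-v_j)^2\partial_i\partial_jf$. By \eqref{eq:epd}, the holomorphic Hessian in period coordinates is therefore
\begin{equation}\label{eq:hess}
\Hess^{2,0}f(v)=\partial_v^2f+\mu\sum_{i<j}\frac{(v_i-v_j)^2}{z_i-z_j}(\partial_if-\partial_jf),
\end{equation}
and it vanishes for $f=\Phi$. Being real and homogeneous, $\Phi$ is a Hermitian form in the periods. It is positive definite by \eqref{eq:der}.
\end{proof}

\begin{lemma}\label{lem:est}
Let $m\ge3$ and $0<\mu_0<1/m$. There is $c>0$ such that $\EE(\im\xi)^2\ge c\,\EE|\xi|^2$ whenever $\mu_0\le\mu<1/m$, $z\in V^\circ$ and $d\Phi(v)=0$.
\end{lemma}

\begin{proof}
All constants will depend only on $m$ and $\mu_0$. After translating, scaling and renumbering, we may assume that $z_m=0$, $z_{m-1}=1$ and $|z_i-z_j|\le1$ for all $i,j$. Use $x=(u_1,\dots,u_{m-2})$ as coordinates on the affine space, and put $A=\sum z_kx_k$ and $B=\sum(z_k-1)x_k$. Then
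\[
\varrho=\Bigl(|1-A|\,|1-B|\prod|x_k|\Bigr)^{2\mu-2}\ \ge\
\varrho_0:=\Bigl((1+|A|)(1+|B|)\prod|x_k|\Bigr)^{2\mu-2}.
\]
Let $\lambda$ be the linear part of the affine function $\xi$. We claim that
\begin{equation}\label{eq:comp}
\int|\lambda|^2\varrho\le C\int|\lambda|^2\varrho_0 .
\end{equation}

Multiplying $x$ by a scalar $\sigma$ with $1\le|\sigma|\le2$ changes $|\lambda|^2\varrho_0$ by a bounded factor. So in proving \eqref{eq:comp} we may replace $\varrho/\varrho_0$ by its average over these $\sigma$. As a function of $\sigma$, this ratio has integrable singularities of order $2-2\mu$ at $1/A$ and $1/B$. Put $\epsilon=1/(16m)$. The average is bounded outside the set
\[
T=\{\tfrac14\le|A|\le2,\ |A-B|\le\epsilon\},
\]
and it is $O(|A-B|^{4\mu-2})$ on $T$, because $4\mu<4/3$.

At each point of $T$ some $|x_k|$ is at least $1/(4m)$. Fix $k$ and the other coordinates. Since $A-B=\sum x_l$, the points of $T$ with $|x_k|\ge1/(4m)$ lie in the disk $|A-B|\le\epsilon$ of the $x_k$-line. If there are any such points, then $\varrho_0$ is constant on this disk up to a bounded factor. On the disk, the maximum of $|\lambda|^2$ is bounded by a constant times its mean, and $|A-B|^{4\mu-2}$ has bounded integral. This proves \eqref{eq:comp}.

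The density $\varrho_0$ is invariant under scalars of modulus one. Hence
\[
\int(\im\xi)^2\varrho\ge\int(\im\xi)^2\varrho_0\ge\tfrac12\int|\lambda|^2\varrho_0,
\]
and so $\EE|\lambda|^2\le2C\,\EE(\im\xi)^2$. Finally, $d\Phi(v)=0$ means that $\re\xi$ has mean zero, so $\EE(\re\xi)^2\le\EE|\lambda|^2$.
\end{proof}

\subsection*{Near the diagonals}
The next lemma is Thurston's local product structure \cite{thu}. We give the proof because we need the dependence on $\mu$.

Let $z^0\in V-\{0\}$ have $k\ge2$ distinct coordinates $c_1,\dots,c_k$, with multiplicities $m_1,\dots,m_k$. Put $p_j=1-m_j\mu$.

\begin{lemma}\label{lem:local}
Near $z^0$, and for $\mu$ near any given value, there are holomorphic coordinates $(\zeta,w^1,\dots,w^k)\in\CC^{k-1}\times\prod V_{m_j}$, smooth in $\mu$ and equivariant for the product of the symmetric groups $S_{m_j}$, in which
\[
\Phi=|\zeta|^2+\sum_j\Phi_{m_j}(w^j).
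\]
\end{lemma}

\begin{proof}
Take small disjoint disks $D_j$ about the $c_j$. Near $\partial D_j$, termwise integration of a Laurent series gives a primitive of $\eta$ of the form $(t-c_j)^{p_j}$ times a holomorphic function. Write it as $\sigma^{p_j}/p_j$. For $z=z^0$ the function $\sigma$ is a coordinate on $D_j$, so for nearby $z$ it still embeds a neighborhood of $\partial D_j$.

Glue $D_j$ by $\sigma$ to the outside of $\sigma(\partial D_j)$ in $\PP^1$. The resulting sphere has a unique affine coordinate $\tau$ such that $\tau=\sigma+O(1)$ at infinity and the values $w^j_i=\tau(z_i)$, for $z_i\in D_j$, have sum zero. The forms $\eta$ and $\sigma^{p_j-1}d\sigma$ patch together to $\prod_i(\tau-w_i^j)^{-\mu}d\tau$, since the ratio is a holomorphic function on the sphere with value $1$ at infinity. So the periods inside $D_j$ are those of $w^j$.

Along a fixed arc from $\partial D_1$ to $\partial D_j$ the two primitives differ by a constant $\zeta_j$. Going around $\partial D_j$ multiplies the primitive there by $e^{2\pi\sqrt{-1}p_j}\ne1$, so its values at the $z_i\in D_j$ are combinations of periods. Hence so is $\zeta_j$.

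The functions $(\zeta,w)$ are holomorphic in $(z,\mu)$ and equivariant. On the stratum through $z^0$ we have $w=0$, and the $\zeta_j$ are the periods for the weights $m_j\mu$, which are coordinates there. The differential of $w$ is an isomorphism on the normal space to the stratum. So $(\zeta,w)$ is a coordinate system.

Now $\Phi$ is a Hermitian form in $\zeta$ and the periods of the $w^j$. A full rotation of $w^j$ multiplies its periods by $e^{2\pi\sqrt{-1}p_j}$ and fixes the others, so these blocks are orthogonal. By monodromy invariance the $j$th block is a multiple of $\Phi_{m_j}$. It remains to rescale the $w^j$ and to change $\zeta$ linearly.
\end{proof}

\subsection*{Shrinking the unit sphere}
Let $\Sigma_\mu=\{z\in V^\circ:\Phi(z)=1\}$, with the metric induced by $g$.

\begin{lemma}\label{lem:flow}
Let $m$, $\mu_0$ and $c$ be as in Lemma \ref{lem:est}, and parameterize $[\mu_0,1/m)$ by $s=\log(p(\mu_0)/p(\mu))\in[0,\infty)$. There are diffeomorphisms $\Sigma_{\mu_0}\to\Sigma_\mu$ for which the pulled back metrics $h_s$ satisfy
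\[
-2h_s\le\frac{dh_s}{ds}\le-2c\,h_s .
\]
\end{lemma}

\begin{proof}
Put $\psi=\partial_\mu\Phi$, and consider the $\mu$-dependent vector field
\[
Z=-\tfrac14\grad\psi-\tfrac{m}{4p}\grad\Phi .
\]
Let $E$ be the real Euler field. Then $\grad\Phi=2E/p$, and differentiating $E\Phi=2p\Phi$ gives $E\psi=2p\psi-2m\Phi$. It follows that $(\partial_\mu+Z)\Phi=0$.

Differentiate the identity $\Hess^{2,0}\Phi=0$ in $\mu$. By \eqref{eq:hess} and \eqref{eq:der} we get
\[
\Hess^{2,0}\psi(v)=\mu^{-1}\partial_v^2\Phi=-mp\Phi\,\EE\xi^2 .
\]
The real Hessians are $\Hess\psi=2\partial_\mu g+2\re\Hess^{2,0}\psi$ and $\Hess\Phi=2g$. So
\[
(\partial_\mu g+L_Zg)(v)=mp\Phi\bigl(\re\EE\xi^2-\EE|\xi|^2\bigr)
=-\frac{2m}{p}\,\frac{\EE(\im\xi)^2}{\EE|\xi|^2}\,g(v).
\]
Since $ds=(m/p)\,d\mu$, Lemma \ref{lem:est} gives the inequalities, provided that the flow of $Z$ exists for all $\mu\in(0,1/m)$.

We first make an observation. The $S_m$-invariant holomorphic vector fields on $V_m$ are generated, over the invariant functions, by homogeneous fields $\vartheta$ that vanish at $0$. These satisfy $\vartheta\Phi_m=O(\Phi_m)$ near $0$. Indeed, by homogeneity it is enough that $\vartheta\Phi_m$ be locally bounded on $V_m-\{0\}$, and this follows from Lemma \ref{lem:local} by induction on $m$.

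Now work in the coordinates of Lemma \ref{lem:local} and put $N_j=\Phi_{m_j}(w^j)$. Let $\partial'$ be the $\mu$-derivative with $(\zeta,w)$ fixed. Then $\partial_\mu-\partial'$ is the real field underlying an invariant holomorphic field. So $\partial_\mu N_j=\partial'N_j+O(N_j)$ and
\[
\psi=\sum_j\partial'N_j+2\re\Bigl(\sum_af_a\bar\zeta_a+\sum_{j,l}f_{jl}\,\vartheta_{jl}N_j\Bigr),
\]
where the $f$'s are invariant holomorphic functions and the $\vartheta_{jl}$ are the homogeneous generators on $V_{m_j}$.

Let $E_j$ be the real Euler field of $V_{m_j}$. An invariant function $f$ has no term linear in $w^j$, so $E_jf=O(|w^j|^2)=O(N_j)$. Hence $E_j\psi=2p_j\partial'N_j+O(N_j)$. As $\grad N_j=2E_j/p_j$, this gives $ZN_j=-\partial'N_j+O(N_j)$. The $\zeta$-derivatives of $\psi$ are bounded. We conclude that
\begin{equation}\label{eq:trap}
(\partial_\mu+Z)N_j=O(N_j),\qquad(\partial_\mu+Z)\zeta=O(1).
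\end{equation}

Suppose that a trajectory with $\Phi=1$ ceases to exist at some $\mu_1\in(0,1/m)$, in either direction of time. Then it accumulates at a point $z^0\ne0$ of the arrangement. Start it at a time close to $\mu_1$ at which it is close to $z^0$. By \eqref{eq:trap} it stays in the chart until time $\mu_1$, and $N_j$ stays bounded away from $0$ whenever $m_j\ge2$. But $N_j(z^0)=0$, a contradiction.
\end{proof}

\subsection*{Short loops}
The next lemma rests on Bowditch's idea of shrinking short loops \cite{bow}, in the form developed in \cite[Ch.~9]{akp}.

\begin{lemma}\label{lem:short}
Let $L$ be a simply connected space with complete length metrics $d_s$, $s\ge0$, such that for some $c>0$
\[
e^{-(s'-s)}d_s\le d_{s'}\le e^{-c(s'-s)}d_s\qquad(s\le s').
\]
Suppose that for each $s$ all balls of some fixed radius are $\CAT(1)$. Then $(L,d_0)$ is $\CAT(1)$.
\end{lemma}

\begin{proof}
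First fix one of the metrics. Call a loop of length $<2\pi$ \emph{majorized} if there is a $1$-Lipschitz map from a (possibly degenerate) convex region $K$ of the unit sphere to $L$ that takes $\partial K$ to the loop, preserving length. Contracting $K$ radially shows that such a loop contracts through loops that are no longer than itself.

Conversely, we claim that a loop which contracts through loops of length $\le\ell<2\pi$ is majorized. We use two results from \cite[Ch.~9]{akp}. By Reshetnyak's theorem, every loop of length $<2\pi$ in a $\CAT(1)$ space is majorized. By the lifting globalization theorem, for each point $q$ of a complete, locally $\CAT(1)$ length space there is a pointed $\CAT(1)$ space $B_q$, with a locally distance preserving map to that space, to which every path from $q$ of length $<\pi/2$ lifts uniquely.

Let $\gamma$ have length $\le\ell$ and be majorized by $K$. Then $K$ lies within distance $\ell/4$ of one of its points. Let $q$ be the image of that point. Take $\epsilon$ smaller than $\pi/2-\ell/4$ and smaller than the radius in the hypothesis, and let $\gamma'$ be a loop of length $\le\ell$ that is uniformly $\epsilon$-close to $\gamma$. Go from $q$ to $\gamma(\tau)$ along the image of a radius of $K$, and then along the geodesic to $\gamma'(\tau)$. These paths have length $<\pi/2$ and depend continuously on $\tau$. So $\gamma'$ lifts to a loop in $B_q$, and is therefore majorized. Since $\epsilon$ does not depend on $\gamma$, the claim follows.

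Now let $\gamma$ have $d_0$-length $\ell<2\pi$. It has a piecewise geodesic null-homotopy, and so contracts through loops of bounded $d_0$-length. For large $s$ these have $d_s$-length $<1$, so $\gamma$ is majorized for $d_s$. Suppose that $\gamma$ is majorized for $d_{s'}$, and let $0\le s'-s<\log(2\pi/\ell)$. Then $\gamma$ contracts through loops of $d_s$-length at most $e^{s'-s}\ell<2\pi$, and so is majorized for $d_s$. After finitely many steps we reach $s=0$.

Apply this to almost geodesic quadrilaterals and pass to the limit. This gives the four-point condition for $d_0$, so $(L,d_0)$ is $\CAT(1)$ by \cite[II.1.11]{bh}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:cat}]
The space $X_m(\mu)$ is the Euclidean cone over the completed universal cover $L_\mu$ of $\Sigma_\mu$. By Berestovskii's theorem \cite[II.3.14]{bh} it is $\CAT(0)$ if and only if $L_\mu$ is $\CAT(1)$. For $m=2$ the space $L_\mu$ is a line. We proceed by induction on $m$.

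The fundamental group of the complement of the arrangement near $z^0\ne0$ is a product of pure braid groups. It injects into $\pi_1(V^\circ)$, as one sees by forgetting strands. So by Lemma \ref{lem:local}, $L_\mu$ is isometric near any point over $z^0$ to an open part of the unit sphere in $\CC^{k-1}\times\prod X_{m_j}(\mu)$. By induction that sphere is $\CAT(1)$. The level set $\{\Phi=1\}\subset V$ is compact, so all balls of some fixed radius in $L_\mu$ are $\CAT(1)$.

These balls are contractible and their regular parts are connected and dense. So every loop can be pushed into the regular part, and $L_\mu$ is simply connected. By Lemma \ref{lem:flow} the spaces $L_\mu$, $\mu\ge\mu_0$, form a family as in Lemma \ref{lem:short}. Hence $L_{\mu_0}$ is $\CAT(1)$, and $\mu_0$ was arbitrary.
\end{proof}

We write $ST_n$ for the $n$th group in the Shephard--Todd list.

\begin{corollary}\label{cor:five}
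The mirror arrangements of $\ZZ/3$, $ST_4$, $ST_{25}$, $ST_{32}$ and $ST_5$ have aspherical complements and $\CAT(0)$ ramifications.
\end{corollary}

\begin{proof}
For $\mu=1/6$ and $m=2,3,4,5$, the periods identify $V_m^\circ/S_m$ isometrically with the regular orbit spaces of the first four groups (\cite{thu}, \cite[\S2.3]{lau}), and $V_m^\circ$ is aspherical. The group $ST_5$ has rank two, so its complement is aspherical and \cite[Thm.~1.2]{pp} applies.
\end{proof}

\section{The degree one case}\label{sect:one}

\subsection*{The ball quotient}
We recall what we need from \cite{dm}, \cite{thu} and \cite[\S9]{hl}. Let $\omega$ be a primitive cube root of unity. The moduli space of stable divisors of degree $12$ on $\PP^1$ is an arithmetic quotient of the ball of a Hermitian $\ZZ[\omega]$-lattice $\Lambda$ of signature $(9,1)$. All inner products in $\Lambda$ are divisible by $\sqrt{-3}$. In this section a \emph{root} is a vector of norm $3$. The nonreduced divisors correspond to the mirrors of the roots, and a half twist acts as a reflection of order three in a root.

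A Del Pezzo surface of degree one has an equation $y^2=x^3+f_4x+f_6$, with $f_k$ a binary form of degree $k$. Thus $\Mcal(1)$ is the quotient by $\GL(2)$ of an open set $U$ in the $12$-dimensional space of such pairs. Its coarse space $M$ is normal and affine. The discriminant $4f_4^3+27f_6^2$ has simple zeros at the nodal anticanonical curves and double zeros at the cuspidal ones. Let $M'\subset M$ be the locus where it is reduced. Then $M-M'$ is the irreducible divisor on which $f_4$ and $f_6$ have a common zero.

Heckman and Looijenga prove the following. The discriminant embeds $M'$ in the moduli space of stable divisors. The period map identifies the normalization of its closure with $\G_o\bs\BB_o$, where $\BB_o$ is the subball orthogonal to a vector $z_o\in\Lambda$ of norm $6$ and $\G_o$ is its stabilizer. The mirrors cut out four $\G_o$-orbits of hyperplanes in $\BB_o$. Their images are irreducible divisors, whose union is the complement of $M'$.

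For a root $\rho$ whose mirror meets $\BB_o$, put
\[
n(\rho)=|\langle\rho,z_o\rangle|^2\in\{0,3,9,12\}.
\]
The lattice spanned by $\rho$ and $z_o$ has discriminant $18-n(\rho)$. By \cite[Thm.~9.3]{hl} the cuspidal curves correspond to the divisor of discriminant $15$, that is, to $n(\rho)=3$. Let $\Hcal$ be the arrangement in $\BB_o$ defined by the roots with $n(\rho)\ne3$, and let $\BB_o^\circ$ be its complement.

\begin{lemma}\label{lem:orb}
We have $M\cong\G_o\bs\BB_o^\circ$, and $\Mt(1)$ and $\BB_o^\circ$ have the same universal cover over $M$.
\end{lemma}

\begin{proof}
Since $M$ is normal, the discriminant defines a birational morphism $M\to\G_o\bs\BB_o$. Its fibers are finite. Indeed, the pairs with a given discriminant $\delta$ define sections of the elliptic K3 surface $27y^2=\delta-4x^3$, and rational curves on a K3 surface do not move. By Zariski's main theorem the morphism is an open embedding. As $M$ is affine, the complement of the image has pure codimension one, so it is a union of some of the four divisors. Since $M-M'$ is the irreducible cuspidal divisor, the complement consists of the other three.

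We next show that neither $\Mt(1)\to M$ nor $\BB_o^\circ\to M$ ramifies along a divisor. A nonscalar element of finite order in $\GL(2)$ fixes a space of pairs of dimension at most $3+4$, and its conjugacy class has dimension $2$. A scalar other than $\pm1$ fixes only pairs with $f_4=0$ or $f_6=0$. So outside a set of codimension at least three, the Bertini involution is the only nontrivial automorphism. There $\Mt(1)\to M$ is unramified and $U\to M$ is a submersion.

Over $M'$, the periods of the discriminant give local holomorphic lifts of $U\to M$ to $\BB_o$. Near a general point of the cuspidal divisor, $f_4$ and $f_6$ have simple zeros at a small distance $a$, and two zeros of the discriminant differ by a unit times $a^{3/2}$. The local monodromy is the cube of a half twist, which acts trivially on the ball. So the lift is single valued and extends across the divisor. Thus $\BB_o^\circ\to M$ has local sections at the general point of every divisor, and is unramified there.

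The universal covers of the manifolds $\Mt(1)$ and $\BB_o^\circ$ are therefore both obtained by normalizing $M$ in the universal cover of the complement of one subvariety of codimension at least two.
\end{proof}

\subsection*{The local arrangements}
The arrangement of all four orbits is not locally a reflection arrangement. At a surface with six cuspidal curves it consists of six generic hyperplanes in a normal space of dimension five. This changes when the cuspidal orbit is left out.

\begin{proposition}\label{prop:local}
For every $x\in\BB_o$, the arrangement defined by $\Hcal$ in $T_x\BB_o$ is an orthogonal product of an empty arrangement and of mirror arrangements of the groups in Corollary \ref{cor:five}.
\end{proposition}

\begin{proof}
A positive definite lattice spanned by roots, with inner products divisible by $\sqrt{-3}$, is an orthogonal sum of copies of four lattices $L_1\subset L_2\subset L_3\subset L_4$ \cite{al09}. Each of these is primitive in the next, and their reflection groups are $\ZZ/3$, $ST_4$, $ST_{25}$ and $ST_{32}$. Let $\Lambda_x$ be the lattice spanned by the roots orthogonal to $x$. We identify $T_x\BB_o$ with $x^\perp\cap z_o^\perp$.

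If no root of $\Lambda_x$ has $n\ge9$, then the arrangement is that of the roots of $\Lambda_x$ orthogonal to $z_o$, and we are done. Otherwise choose a root $\rho$ with $n(\rho)\in\{9,12\}$. After multiplying it by a unit we have $\re\langle\rho,z_o\rangle=3$. Then $\rho'=z_o-\rho$ is also a root of $\Lambda_x$.

Suppose that $\rho$ and $\rho'$ lie in different summands. A root that is proportional to neither has $n<9$. So it either has $n=3$ or is orthogonal to both. The arrangement is then the orthogonal product of the hyperplane $(\rho-\rho')^\perp$ and the arrangement of the roots orthogonal to $\rho$ and $\rho'$.

It remains to treat the case where $z_o$ lies in one summand $L_k$. The other summands split off. First let $k=4$. We realize $L_4$ as the set of vectors in $\ZZ[\omega]^4$ whose reduction modulo $\sqrt{-3}$ lies in the span of $(1,-1,1,0)$ and $(1,1,0,1)$ in $\FF_3^4$. Suppose that $z_o=\sqrt{-3}\,(1,1,0,0)$, so that $z_o^\perp=\{(u,-u,v,w)\}$. Up to units, the roots with $n\neq3$ are the following, where $a,b\in\ZZ/3$ and $a\ne0$.
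\[
\begin{array}{l|c|l}
\text{root}&n&\text{hyperplane}\\\hline
\sqrt{-3}\,e_3&0&v=0\\
(1,-1,\omega^b,0)&0&v=-2\omega^bu\\
\sqrt{-3}\,e_4&0&w=0\\
\sqrt{-3}\,e_1,\ \sqrt{-3}\,e_2&9&u=0\\
(1,-\omega^a,\omega^b,0)&9&v=\omega^{a+b}u\\
(1,1,0,\omega^b)&12&w=0
\end{array}
\]
By Steinberg's theorem, the stabilizer of $z_o$ in $ST_{32}$ is generated by the reflections in the first three rows. It is $ST_4\times\ZZ/3$, of order $72$. So the orbit of $z_o$ has $155520/72=2160$ elements. These are all the vectors of norm $6$, because $L_4$ is a rescaled $E_8$ lattice. Our choice of $z_o$ was therefore no restriction.

In the $(u,v)$-plane, with its metric $2|u|^2+|v|^2$, the first two rows give the four mirrors of $ST_4$, and the rows with $n=9$ give their orthogonal complements. These eight lines are the mirrors of $ST_5$. So the arrangement is that of $ST_5\times\ZZ/3$.

If $k<4$, embed $L_k$ in $L_4$. We then get those hyperplanes of the table whose normal vectors lie in $z_o^\perp\cap(\CC\otimes L_k)$, a space of dimension at most two. These are either the eight mirrors of $ST_5$, or at most two mutually orthogonal hyperplanes.
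\end{proof}

\subsection*{The universal cover}
We use the following theorem of Allcock \cite[Thm.~1.3]{al13}. In a complete connected Riemannian manifold of nonpositive curvature, take a locally finite arrangement of closed totally geodesic submanifolds of real codimension two, and let $X$ be its ramification. The tangent cones of $X$ are the completions of the induced covers of the complements of the tangent arrangements. If these cones are $\CAT(0)$ and these complements are aspherical, then $X$ is $\CAT(0)$ and the universal cover of the complement of the arrangement is contractible.

\begin{proof}[Proof of Theorem \ref{thm:asph}]
Let $X$ be the ramification of $(\BB_o,\Hcal)$, and let $x\in\BB_o$. The complement in $\BB_o$ of the hyperplanes of $\Hcal$ through $x$ contains $\BB_o^\circ$ and is homotopy equivalent to the local complement at $x$. So the local fundamental group injects into $\pi_1(\BB_o^\circ)$. The tangent cones of $X$ are therefore the ramifications of the arrangements of Proposition \ref{prop:local}. By Corollary \ref{cor:five}, Allcock's theorem applies. So $\BB_o^\circ$ is aspherical, and by Lemma \ref{lem:orb} so is $\Mt(1)$.

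The group $G_1$ acts on $X$ through lifts of elements of $\G_o$. A finite subgroup $H$ fixes a point of the complete $\CAT(0)$ space $X$, say over $x$. It then acts, by lifts of unitary maps, on the universal cover of $(T_x\BB_o)^\circ$. It is enough to find a fixed point there, since we can scale it down and exponentiate.

This cover is the product of a vector space and of the covers $\widetilde T_j$ belonging to the irreducible factors in Proposition \ref{prop:local}, and $H$ permutes these factors. So it suffices to show that the stabilizer $H_j$ of a factor $\widetilde T_j$ has a fixed point in it. Scalar multiplication makes $\widetilde T_j$ a principal $\CC$-bundle. Its base is a point, a disk, or the Teichm\"uller space of a sphere with five or six punctures. A finite group of biholomorphisms of the base has a fixed point. For the Teichm\"uller spaces this is because biholomorphisms come from mapping classes \cite{ek}, so that Kerckhoff's theorem \cite{ker} applies. On the fiber over that point the finite group $H_j$ acts by translations, hence trivially.
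\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:all}]
We now know that $\Mt(d)$ is aspherical for all $d\le5$. Its fundamental group is the kernel of $G_d\to W$. Put the first four points in standard position. Then $\Mt(d)$ is the complement of a hypersurface in $(\CC^\times)^{10-2d}$, so it has the homotopy type of a finite complex of dimension at most $10-2d$. A compact torus on which one monomial of the equation of the hypersurface dominates all the others together lies in $\Mt(d)$. It defines a nonzero homology class in degree $10-2d$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{akp} S.~Alexander, V.~Kapovitch, A.~Petrunin, \emph{Alexandrov geometry: foundations}, Grad.\ Stud.\ Math.\ 236, Amer.\ Math.\ Soc., 2024.

\bibitem{al00} D.~Allcock, \emph{Asphericity of moduli spaces via curvature}, J.\ Differential Geom.\ 55 (2000), 441--451; see also arXiv:math/9905167.

\bibitem{al09} D.~Allcock, \emph{On the $Y_{555}$ complex reflection group}, J.\ Algebra 322 (2009), 1454--1465.

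\bibitem{al13} D.~Allcock, \emph{Completions, branched covers, Artin groups and singularity theory}, Duke Math.\ J.\ 162 (2013), 2645--2689; arXiv:1106.3459.

\bibitem{abl} D.~Allcock, T.~Basak, E.~Looijenga, \emph{The moduli space of cubic surfaces and its orbifold fundamental group}, arXiv:2610.16080.

\bibitem{bow} B.~Bowditch, \emph{Notes on locally CAT(1) spaces}, in: Geometric group theory (Columbus, 1992), de Gruyter, 1995, 1--48.

\bibitem{bh} M.~Bridson, A.~Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{dm} P.~Deligne, G.~D.~Mostow, \emph{Monodromy of hypergeometric functions and non-lattice integral monodromy}, Publ.\ Math.\ IH\'ES 63 (1986), 5--89.

\bibitem{ek} C.~Earle, I.~Kra, \emph{On holomorphic mappings between Teichm\"uller spaces}, in: Contributions to analysis, Academic Press, 1974, 107--124.

\bibitem{har} R.~Harris, \emph{The kernel of the monodromy of the universal family of degree $d$ smooth plane curves}, arXiv:1904.10355.

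\bibitem{hl} G.~Heckman, E.~Looijenga, \emph{The moduli space of rational elliptic surfaces}, Adv.\ Stud.\ Pure Math.\ 36 (2002), 185--248; arXiv:math/0010020.

\bibitem{is} B.~Ion, S.~Sahi, \emph{Triple groups and Cherednik algebras}, Contemp.\ Math.\ 417 (2006), 183--206; arXiv:math/0304186.

\bibitem{ker} S.~Kerckhoff, \emph{The Nielsen realization problem}, Ann.\ of Math.\ 117 (1983), 235--265.

\bibitem{lp} C.~Labru\`ere, L.~Paris, \emph{Presentations for the punctured mapping class groups in terms of Artin groups}, Algebr.\ Geom.\ Topol.\ 1 (2001), 73--114.

\bibitem{lek} H.~van der Lek, \emph{The homotopy type of complex hyperplane complements}, thesis, Nijmegen, 1983.

\bibitem{lib} A.~Libgober, \emph{On the fundamental group of the space of cubic surfaces}, Math.\ Z.\ 162 (1978), 63--67.

\bibitem{lon1} M.~L\"onne, \emph{Fundamental groups of projective discriminant complements}, Duke Math.\ J.\ 150 (2009), 357--405.

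\bibitem{lon2} M.~L\"onne, \emph{Fundamental groups of moduli stacks of smooth Weierstrass fibrations}, arXiv:0712.3374.

\bibitem{loo} E.~Looijenga, \emph{Artin groups and the fundamental groups of some moduli spaces}, J.\ Topol.\ 1 (2008), 187--216; arXiv:math/9801117.

\bibitem{lau} E.~Looijenga, \emph{Uniformization by Lauricella functions---an overview of the theory of Deligne--Mostow}, Progr.\ Math.\ 260 (2007), 207--244; arXiv:math/0507534.

\bibitem{mat} M.~Matsumoto, \emph{A presentation of mapping class groups in terms of Artin groups and geometric monodromy of singularities}, Math.\ Ann.\ 316 (2000), 401--418.

\bibitem{pp} D.~Panov, A.~Petrunin, \emph{Ramification conjecture and Hirzebruch's property of line arrangements}, Compos.\ Math.\ 152 (2016), 2443--2460; arXiv:1312.6856.

\bibitem{thu} W.~Thurston, \emph{Shapes of polyhedra and triangulations of the sphere}, Geom.\ Topol.\ Monogr.\ 1 (1998), 511--549.

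\end{thebibliography}

\end{document}
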